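\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\1}{\mathbf 1}
\newcommand{\tb}{t_{\mathbf b}}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\Qg}{Q_{\mathrm{gain}}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{A Free Ball in a Boltzmann Gas:\\ BV Well-Posedness and the $t^{-3/2}$ Law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

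\begin{abstract}
Consider a ball moving freely in a three-dimensional hard-sphere gas, with the diffuse boundary condition. We prove that the coupled Newton--Boltzmann system is well posed in BV. For every Knudsen number and every mass, small disturbances are global, and the velocity of the ball decays like $t^{-3/2}$ with the amplitude predicted by hydrodynamics. At large Knudsen number this holds for arbitrary initial speed, spin and temperature. The main tools are a BV estimate for a moving wall and a Liouville theorem for outgoing solutions.
\end{abstract}

\section{Introduction}

A solid body in a rarefied gas is a wall whose motion is one of the unknowns. We study a ball of radius $\e$ and centre $X(t)$. The gas obeys
\begin{equation}\label{B}
\p_tF+v\cdot\nabla_xF=Q(F,F),\qquad x\in\Omega(t)=\{|x-X(t)|>\e\},\quad v\in\R^3 .
\end{equation}
The molecules are hard spheres: $Q(F,G)=\Qg(F,G)-\frac12(\nu[F]G+\nu[G]F)$, where
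\[
\Qg(F,G)=\int_{\R^3}\!\int_{\Sp}|(v-u)\cdot\omega|F(u')G(v')\ud\omega\ud u,\qquad \nu[F]=2\pi\int|v-u|F(u)\ud u,
\]
with $v'=v-[(v-u)\cdot\omega]\omega$ and $u'=u+v-v'$. At infinity the gas is at rest, with distribution $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$. Thus $1/\e$ is the Knudsen number, up to a constant factor.

The ball has velocity $V=X'$, angular velocity $\Lambda/\e$ and uniform temperature $T$. We write $Y=(V,\Lambda,T-1)$. At the point $X+\e n$, $n\in\Sp$, the wall has velocity $u_w=V+\Lambda\times n$. The phase boundary splits into
\[
\gamma_+=\{n\cdot(v-V)<0\}\ \ (\textit{arriving particles}),\qquad
\gamma_-=\{n\cdot(v-V)>0\}\ \ (\textit{emitted particles}),
\]
and we put $\mathrm d\gamma=|n\cdot(v-V)|\ud n\ud v$. The \textit{diffuse boundary condition} is
\begin{equation}\label{BC}
F=M_Y\,j[F]\ \text{ on }\gamma_-,\qquad M_Y=\frac{e^{-|v-u_w|^2/2T}}{2\pi T^2},\qquad j[F]=\int\big(n\cdot(V-v)\big)_+F\ud v .
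\end{equation}
The mass, moment of inertia and heat capacity of the ball are $m_1\e^2$, $m_2\e^4$ and $m_3\e^2$, where $m_1,m_2,m_3>0$ are arbitrary. The balance of momentum, angular momentum and energy reads
\begin{equation}\label{N}
(m_1V',\,m_2\Lambda',\,m_3T')=\int_{\Sp}\!\int_{\R^3}\Big(v,\ n\times v,\ \tfrac12|v-u_w|^2\Big)\,n\cdot(V-v)\,F\ud v\ud n .
\end{equation}
Using (\ref{BC}) we write this as $Y'=\cG(Y,F)$, where $\cG$ is linear in $F|_{\gamma_+}$.

The gas domain is non-convex. For a fixed non-convex domain, Kim \cite{Kim} showed that discontinuities form at the wall and travel into the gas. Guo, Kim, Tonon and Trescases \cite{GKTT} then proved that solutions are BV. For a free body this regularity decides well-posedness: two candidate motions give gases in different domains, and comparing them costs one derivative of $F$.

The physical question is how the body comes to rest. For a gas \emph{without} collisions, Caprino, Marchioro and Pulvirenti \cite{CMP} found that a disk approaches its limiting velocity like $t^{-5}$ under specular reflection. The rate is $t^{-4}$ under diffuse reflection \cite{ACMP}; see also \cite{CS}. In a viscous fluid the expected law is the $t^{-3/2}$ long-time tail of Alder and Wainwright \cite{AW,Wi}, and decay estimates for a solid in an incompressible Navier--Stokes fluid are proved in \cite{EMT}. For a gas with collisions, Ukai and Asano \cite{UA} treated a fixed obstacle in a slow stream, and Tsuji and Aoki \cite{TA} computed the damping of a plate numerically. A free boundary problem for the Boltzmann equation has recently been considered by Chang, Duan and Liu \cite{CDL}; nothing from that paper is used here. We know of no earlier theorem giving the law of decay for a body in a three-dimensional Boltzmann gas. This paper provides one.

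\vspace{4pt}

Fix $0<\theta<\frac12$, and let $w=\vv^3e^{\theta|v|^2}$ and $z=e^{\theta|v|^2/4}$. We put $f=F-\mu$ in $\Omega(t)$ and $f=0$ in the ball, and
\[
\|f\|_p=\sup_v\,w(v)\|f(\cdot,v)\|_{L^p_x},\qquad \nn f=\|f\|_1+\|f\|_\infty,\qquad
\TV(F)=\int z^2\,|\nabla_xF(\cdot,v)|(\Omega)\ud v .
\]
All suprema are essential suprema, and dependence of constants on $\theta$ and the $m_i$ is suppressed. A \textit{solution} is a pair $(F,Y)$ such that, on compact time intervals, $Y$ is Lipschitz, $0<T<1/(2\theta)$, $F\ge0$ and $\|F\|_\infty$ is bounded. Equation (\ref{B}) is to hold along almost every straight line, and (\ref{BC}), (\ref{N}) are to hold for the limits along these lines.

\begin{theorem}\label{T1}
Let $\e>0$. Assume $F_0\ge0$, $\nn{f_0}+\TV(F_0)<\infty$, and that $Y_0$ lies in a compact set $\cY$ on which $0<T<1/(2\theta)$. Put $A=\max\{1,\|F_0\|_\infty\}$. Then (\ref{B})--(\ref{N}) has a unique solution on an interval $[0,\tau]$, with $\tau=\tau(\e,A,\cY)>0$. It satisfies $\|F(t)\|_\infty\le C_1A$, with $C_1=C_1(\cY)$ independent of $\e$, and
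\[
\sup_{t\le\tau}\TV(F(t))+\|j[F]\|_{BV((0,\tau)\times\Sp)}\ \lesssim_{\e,A,\cY}\ 1+\|f_0\|_1+\TV(F_0).
\]
\end{theorem}

The total momentum and the total excess heat
\begin{equation}\label{pq}
\mathbf p=\iint vf+\e^2m_1V,\qquad
\mathbf q=\iint\frac{|v|^2-5}2f+\e^2\Big(\frac{m_1|V|^2+m_2|\Lambda|^2}2+m_3(T-1)\Big)
\end{equation}
are conserved. Let $\kappa_1,\kappa_2>0$ be the Chapman--Enskog kinematic viscosity and thermal diffusivity of the gas (see Lemma \ref{EP}). The main result is the following.

\begin{theorem}\label{T2}
For every $\bar\e>0$ there is $\delta_0>0$ with the following property. If $0<\e\le\bar\e$, and the data of Theorem \ref{T1} satisfy $\delta:=\nn{f_0}+|Y_0|\le\delta_0$, then the solution is global and
\begin{equation}\label{decay}
\|f(t)\|_\infty+|Y(t)|\lesssim_{\bar\e}\delta(1+t)^{-3/2},\qquad\|f(t)\|_2\lesssim_{\bar\e}\delta(1+t)^{-3/4}.
\end{equation}
Moreover, as $t\to\infty$,
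\begin{equation}\label{tail}
t^{3/2}V(t)\to\frac23\,\frac{\mathbf p}{(4\pi\kappa_1)^{3/2}},\qquad t^{3/2}\Lambda(t)\to0,\qquad
t^{3/2}(T(t)-1)\to\frac25\,\frac{\mathbf q}{(4\pi\kappa_2)^{3/2}} .
\end{equation}
\end{theorem}

For a small ball the initial motion need not be small. Let $Y^{\rm fm}$ solve the \textit{free-molecular law} $Y'=\cG(Y,\mu)$, $Y(0)=Y_0$.

\begin{theorem}\label{T3}
Let $V_0,\Lambda_0\in\R^3$ and $T_0>0$ be arbitrary, and let $\theta$ be sufficiently small depending on $Y_0$. There is $\e_0>0$ such that, if $\e\le\e_0$, $F_0\ge0$, $\nn{f_0}\le\e$ and $\TV(F_0)<\infty$, then the solution is global and satisfies (\ref{tail}). Furthermore $\sup_{t\ge0}|Y-Y^{\rm fm}|\to0$ as $\e\to0$.
\end{theorem}

\begin{remark}
Suppose a ball of mass $M$ is thrown with velocity $V_0$ into a gas at rest. Then (\ref{tail}) reads
\[
V(t)\sim\frac{MV_0}{12(\pi\kappa_1t)^{3/2}} .
\]
This is the amplitude predicted in \cite{AW,Wi}. It does not involve the radius, and it shows that the first rate in (\ref{decay}) is optimal. Theorem \ref{T3} covers supersonic throws. The free-molecular law decays exponentially (Lemma \ref{fm}), so it is a uniformly good approximation and yet has the wrong long-time behavior for every $\e>0$.
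\end{remark}

We do not treat other shapes, and the constant $\delta_0$ is not explicit.

\vspace{4pt}

We now describe the proof. The first difficulty is to compare two motions. In the frame of the ball, the difference of two solutions is driven by $(V_1-V_2)\cdot\nabla_xF$. We therefore need BV bounds for $F$ and for its wall flux, for a wall whose velocity is only Lipschitz. As in the double iteration of \cite{GKTT}, the boundary estimate closes because few emitted particles return to the wall. We do not construct a neighborhood of the singular set. Instead we compare $F$ with its translate by $h$, line by line. The lines which turn around within distance $|h|$ of the sphere have measure $O(|h|)$, and all other lines cross that shell monotonically.

The second difficulty is decay. The moving domain cannot be treated as a perturbation of a fixed one, because of the same loss of a derivative. We regard the ball as a source for the linearized equation in the whole space, and prove (\ref{decay}) and (\ref{tail}) by rescaling at large times. Weak limits suffice, and in the limit the ball is at rest. The limit is a bounded solution of the linearized coupled system for $t\le0$ which receives nothing from infinity. Such solutions may have infinite energy, but we prove that they vanish (Proposition \ref{Liou}).

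Several tools are borrowed. Comparison with the whole space goes back to \cite{UA}, and the passage from $L^2$ to $L^\infty$ follows \cite{Guo}. The splitting of the collision operator is that of \cite{Caf,GMM}. The use of $L^1$ smallness to control large amplitudes, in Theorem \ref{T3}, follows \cite{DHWY}.

\section{Preliminary}

Put $\nu=\nu[\mu]\simeq\vv$ and $\cL=-2Q(\mu,\cdot)=\nu-K$. On $H=L^2(\mu^{-1}\mathrm dv)$, the kernel of $\cL$ is spanned by $\mu,v\mu,|v|^2\mu$, and $\cL$ is coercive on its orthogonal complement \cite{UY}. Let $\Pi$ be the orthogonal projection onto the kernel. Define
\[
\cK h=\Qg(|h|,1/w)+\nu[|h|]\mu,\qquad\text{so that }|Kh|\lesssim\cK h .
\]

\begin{lemma}\label{coll}
Let $1\le p,q,r\le\infty$.
\begin{enumerate}
\item[(i)] $\|\vv^{-1}Q(f,g)\|_r\lesssim\|f\|_p\|g\|_q$ if $1/r=1/p+1/q$.
\item[(ii)] $\|\vv\cK h\|_p\lesssim\|h\|_p$. For each $\eta>0$ we have, pointwise,
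\[
\cK h\le\cK_\eta h+C_\eta w^{-1}\int|h|\ud v,\qquad\text{where }\|\cK_\eta h\|_p\le\eta\|h\|_p .
\]
\item[(iii)] The map $h\mapsto\Qg(|h|,1/w)+\nu[|h|]/w$ is bounded on $L^1(z\ud v)$ and on $L^1(z^2\ud v)$.
\item[(iv)] On $\{h:wh\in L^\infty_v\}$, $K$ is a norm limit of finite sums $\sum_i\chi_i\int h\psi_i\ud v$ with $\psi_i\in C_c^\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Conservation of energy gives
\[
\frac{w(v)}{w(v')w(u')}\lesssim e^{-\theta|u|^2}\big(\langle v'\rangle^{-3}+\langle u'\rangle^{-3}\big).
\]
With the inequalities of Minkowski and H\"older this proves (i). The image of $|(v-u)\cdot\omega|\ud\omega$ under $\omega\mapsto v'$, or $\omega\mapsto u'$, is $2|v-u|^{-1}\ud S$ on the sphere with diameter $[u,v]$. The integral of $\langle\cdot\rangle^{-3}$ over any sphere is $O(1)$. Hence
\[
w\,\Qg(1/w,1/w)\lesssim\int e^{-\theta|u|^2}|v-u|^{-1}\ud u\lesssim\vv^{-1},
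\]
which gives the first bound in (ii). Carleman's formula is
\[
\Qg(g,h)(v)=2\int\frac{h(u)}{|v-u|}\int_{v+e^\perp}g\ud S\ud u,\qquad e=\frac{u-v}{|u-v|},
\]
and it shows that $\Qg$ is symmetric. For $g=1/w$ the kernel is $O(|v-u|^{-1}e^{-\theta(v\cdot e)^2})$. Let $\cK_\eta$ be the part of $\cK$ on which $|v|>R$, $|u|>R'$ or $|v-u|<1/R'$. Taking $R$ and then $R'$ large completes (ii).

Since $|v|^2-|u|^2=(v\cdot e)^2-(u\cdot e)^2$, the same kernel multiplied by $e^{\theta'(|v|^2-|u|^2)}$ is $O(|v-u|^{-1}e^{-c|v-u|^2})$ for $0<\theta'<\theta$. This gives (iii), the term with $\nu$ being immediate. Finally, the weighted kernel of $K$ is a continuous function of $v$ with values in $L^1_u$, and it vanishes at infinity. This gives (iv).
\end{proof}

For fixed $v$, the map $(t,n)\mapsto X(t)+\e n-tv$ has Jacobian $\e^2|n\cdot(v-V)|$. By the area formula, almost every line meets the moving sphere transversally, and finitely often in bounded time. Summing over the crossings and integrating over lines produces the measure $\e^2\ud\gamma\ud t$. This gives Green's formula and, when $\|f\|_1$ is locally bounded in time, the conservation of (\ref{pq}).

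\begin{lemma}\label{recoll}
Suppose a particle of velocity $v$ leaves the ball at time $t-s$ and hits it at time $t$. Let $\bar V$ be the mean of $V$ on $[t-s,t]$. Then $|v-\bar V|\le2\e/s$, and at both ends $|n\cdot(v-V)|\le\sup_{[t-s,t]}|V-\bar V|$.
\end{lemma}

\begin{proof}
If $n_0$ and $n_1$ are the normals at the two ends, then $s(v-\bar V)=\e(n_1-n_0)$. Thus $n_1\cdot(v-\bar V)\ge0\ge n_0\cdot(v-\bar V)$. On the other hand $n_1\cdot(v-V(t))\le0\le n_0\cdot(v-V(t-s))$.
\end{proof}

The next lemma is proved in the appendix. Put $\mathcal E(Y)=\frac12m_1|V|^2+\frac12m_2|\Lambda|^2+m_3(T-1-\log T)$.

\begin{lemma}\label{fm}
The field $\cG(\cdot,\mu)$ is smooth and vanishes at $0$. On each compact subset of $\{T>0\}$ we have $\nabla\mathcal E\cdot\cG(Y,\mu)\le-c|Y|^2$. Hence $Y^{\rm fm}$ decays exponentially, and so does $e^{t\mathcal A}$, where $\mathcal A=D_Y\cG(0,\mu)$.
\end{lemma}

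Let $\tb=\tb(t,x,v)$ be the backward exit time from the moving domain, and let $E_s=\exp(-\int_0^s\nu[F](t-r,x-rv,v)\ud r)$. Then
\begin{equation}\label{Duh}
f=g+b,\qquad g=\1_{\tb>t}E_tf_0(x-tv,v)+\int_0^{t\wedge\tb}E_s\,\mathcal H(t-s,x-sv,v)\ud s .
\end{equation}
Here $\mathcal H=\Qg(f,F+\mu)-\nu[f]\mu$, and $b=\1_{\tb\le t}E_{\tb}(M_Yj[F]-\mu)$ is evaluated at the point of emission. Put $I(t)=\sup_n\int_{\gamma_+}\vv^3|f|\ud v$. If $Y$ stays in a compact set on which $0<T<1/(2\theta)$, then
\begin{equation}\label{wall}
\vv w\,|M_Yj[F]-\mu|\lesssim|Y|+I,\qquad|Y'-\cG(Y,\mu)|\lesssim I .
\end{equation}

\begin{lemma}\label{grow}
Let $\e\le\bar\e$. As long as $\|F\|_\infty\le A$ and $Y$ stays in such a compact set,
\begin{align*}
\|f(t)\|_\infty+|Y(t)|&\le Ce^{Ct}(\|f_0\|_\infty+|Y_0|),\\
\|f(t)\|_p&\le Ce^{Ct}\big(\|f_0\|_p+\e^{2/p}(\|f_0\|_\infty+|Y_0|)\big),\qquad p=1,2,
\end{align*}
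with $C$ independent of $\e$.
\end{lemma}

\begin{proof}
We have $|\mathcal H|\lesssim\cK f$. On $[0,\tau]$, Lemma \ref{recoll} confines returning particles to a slab of width $O(\tau)$ in $v$. So $I\lesssim\|f_0\|_\infty+\tau\sup\|f\|_\infty$. Insert this in (\ref{wall}) and (\ref{Duh}), absorb the terms with a factor $\tau$, and iterate in time. This gives the first bound. The support of $b(t,\cdot,v)$ has volume $O(\e^2\vv t)$, so the second bound follows by iterating (\ref{Duh}).
\end{proof}

We next turn to the whole space. Let $S(t)g=e^{-\nu t}g(x-tv,v)$ and $\cB=-v\cdot\nabla_x-\cL$. The semigroup $e^{t\cB}$ is given by its Dyson series in $S$ and $K$. For fixed $t$ it is bounded for each norm $\|\cdot\|_p$, it is weak-$*$ continuous for $\|\cdot\|_\infty$, and it conserves the five moments $\iint(1,v,|v|^2)g$.

\begin{lemma}[\cite{EP,UY}]\label{EP}
There are $r_0,c>0$ such that, in the operator norm of $H$ and uniformly in $\xi$,
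\[
e^{-t(iv\cdot\xi+\cL)}=\1_{|\xi|\le r_0}\sum_{k=1}^5e^{t\lambda_k(\xi)}P_k(\xi)+O(e^{-ct}).
\]
Here $\mathrm{Re}\,\lambda_k\le-c|\xi|^2$ and $P_k(\xi)=P_k^0(\xi/|\xi|)+O(|\xi|)$. Up to $O(|\xi|^3)$,
\[
\lambda_{1,2}=\pm i\sqrt{5/3}\,|\xi|-\kappa_0|\xi|^2,\qquad\lambda_{3}=\lambda_4=-\kappa_1|\xi|^2,\qquad\lambda_5=-\kappa_2|\xi|^2,
\]
with $\kappa_0,\kappa_1,\kappa_2>0$. The $P_k^0$ are orthogonal projections with sum $\Pi$. The range of $P_3^0+P_4^0$ is $\{\mu\,u\cdot v:u\perp\xi\}$, and that of $P_5^0$ is spanned by $\mu(|v|^2-5)$.
\end{lemma}

\begin{lemma}\label{whole}
For $2\le p\le\infty$ we have $\|e^{t\cB}g\|_p\lesssim(1+t)^{-\frac32(1-\frac1p)}\nn g$. As $t\to\infty$, $t^{3/2}e^{t\cB}g$ converges weakly-$*$ to
\[
\ell[g]=\mu\Big(\bar u\cdot v+\bar\vartheta\,\frac{|v|^2-5}2\Big),\qquad
\bar u=\frac23\frac{\iint vg}{(4\pi\kappa_1)^{3/2}},\qquad\bar\vartheta=\frac25\frac{\iint\frac12(|v|^2-5)g}{(4\pi\kappa_2)^{3/2}} .
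\]
\end{lemma}

\begin{proof}
Assume $\nn g=1$. Write $K=K_0+K_1$ with $K_0=\1_{|v|\le R}K$. By Lemma \ref{coll}(ii), for large $R$ the semigroup $S_1$ of $-v\cdot\nabla_x-\nu+K_1$ decays exponentially in every $\|\cdot\|_p$. We have
\begin{equation}\label{split}
u(t):=e^{t\cB}g=S_1(t)g+\int_0^te^{(t-s)\cB}K_0S_1(s)g\ud s .
\end{equation}
The function $K_0S_1(s)g$ has bounded support in $v$. So it is $O(e^{-cs})$ in $L^2_xH$, and its Fourier transform is $O(e^{-cs})$ in $L^\infty_\xi H$. By Lemma \ref{EP}, $\varrho=\int|u|\ud v$ satisfies
\begin{equation}\label{rho}
\|\varrho(t)\|_{L^2}\lesssim(1+t)^{-3/4},\qquad\|\varrho(t)\|_{L^2+L^\infty}\lesssim(1+t)^{-3/2}.
\end{equation}
From $u=S(t)g+\int_0^tS(t-s)Ku\ud s$ and Lemma \ref{coll}(ii), on any bounded time interval,
\begin{equation}\label{up}
\sup(1+t)^\beta\|u\|_p\lesssim1+\sup(1+t)^\beta\|\varrho\|_{L^p},\qquad0\le\beta\le\tfrac32 .
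\end{equation}
This settles $p=2$. Integrating the same Duhamel formula in $v$ gives
\[
\varrho(t,x)\lesssim e^{-ct}+\int_0^te^{-cs}\Big(\eta\|u(t-s)\|_\infty+C_\eta\int w^{-1}\varrho(t-s,x-sv)\ud v\Big)\mathrm ds .
\]
The inner integral is bounded by $C\|u\|_\infty$, and also by $C(1+s^{-3/2})\|\varrho\|_{L^2+L^\infty}$. Use the first bound for $s\le s_0$ and the second for $s>s_0$. If $\eta$ and then $s_0$ are small, (\ref{rho}) and (\ref{up}) settle $p=\infty$. The other exponents follow by interpolation.

For the limit, apply Lemma \ref{EP} in (\ref{split}) and substitute $\xi=\zeta/\sqrt t$. The terms $k=1,2$ contain the factor $e^{\pm i\sqrt{5t/3}|\zeta|}$, and tend to zero by the Riemann--Lebesgue lemma. The others converge by dominated convergence. We use $(2\pi)^{-3}\int e^{-\kappa|\zeta|^2}\ud\zeta=(4\pi\kappa)^{-3/2}$, the mean value $\frac23$ of the projection onto $\zeta^\perp$, and $\int\frac14(|v|^2-5)^2\mu=\frac52$. Finally, $\int_0^\infty K_0S_1(s)g\ud s$ has the same five moments as $g$, by the conservation laws.
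\end{proof}

We call a bounded function $\sigma$ on the whole space a \textit{beam} if $(\p_t+v\cdot\nabla_x+\nu)\sigma=0$ in $\Omega(t)$, and if $\sigma$ either vanishes initially in $\Omega$ or is defined for all earlier times. Put
\[
a[\sigma](t)=\sup\{w|\sigma(t,x,v)|:\ |x-X(t)|\le\e+1,\ v\in\R^3\}.
\]
If $\e\le\bar\e$ and $V$ is bounded, then
\begin{equation}\label{beam}
\nn{\sigma(t)}\lesssim\sup_{s\ge0}e^{-cs}a[\sigma](t-s).
\end{equation}
Indeed, follow a line backward until it enters $\{|x-X|<\e+1\}$. If it never does, then $\sigma=0$ on it. The points $x$ for which it does so within time $s$ have volume $O(1+\vv s)$, while the damping over that time is at least $e^{-c\vv s}$.

\section{BV and Trace Estimates for a Moving Wall}

In this section we prove Theorem \ref{T1}. We use $y=x-X(t)\in D=\{|y|>\e\}$, write $G(t,y,v)=F(t,X(t)+y,v)$, and put $|d|_z=\iint z|d|\ud y\ud v$. Fix a compact neighborhood $\cY'$ of $\cY$ on which $0<T<1/(2\theta)$, and let $L_*=1+\|f_0\|_1+\TV(F_0)$.

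A triple $(Y,G,j)$ on $[0,\tau]$ is \textit{admissible} if $Y(0)=Y_0$, $Y(t)\in\cY'$, and
\begin{gather*}
0\le j\le C_0A,\qquad0\le wG\le C_1A,\qquad|Y'|\le C_2A,\qquad\|G(t)-\mu\|_1\le L_0,\\
\|j\|_{BV}\le L_1,\qquad\TV(G(t))\le L_2,\qquad|G(t)-G(t')|_z\le L_3|t-t'| .
\end{gather*}
Given such a triple, solve along characteristics
\begin{equation}\label{it}
\big(\p_t+(v-V)\cdot\nabla_y+\nu[G]\big)\tilde G=\Qg(G,G),\qquad\tilde G(0)=G_0,\qquad\tilde G=M_Yj\ \text{ on }\gamma_- .
\end{equation}
Then put $\tilde\jmath=j[\tilde G]$ and $\tilde Y=Y_0+\int_0^t\cG(Y,\tilde G)\ud s$. Constants in this section may depend on $\e$, $A$ and $\cY$, but not on $\tau\le1$ or on the $L$'s unless this is indicated.

\begin{proposition}\label{P1}
One can choose $C_0,C_1,C_2$ depending only on $\cY$, then $L_0,\dots,L_3\lesssim L_*$, and $\tau$ independent of $L_*$, so that $(\tilde Y,\tilde G,\tilde\jmath)$ is admissible. For two admissible triples put
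\[
\Delta(t)=|Y_1-Y_2|+|G_1-G_2|_z,\qquad J(t)=\int_0^t\!\int_{\Sp}|j_1-j_2| .
\]
Then the corresponding quantities for the images satisfy
\begin{equation}\label{contr}
\tilde\Delta(t)\le CJ(t)+C_{L_*}\int_0^t\Delta,\qquad\tilde J(t)\le C\tau J(t)+C_{L_*}\int_0^t\Delta .
\end{equation}
\end{proposition}

The sup bounds are immediate. Lemma \ref{coll}(ii) gives $w\tilde G\le A+CC_0A+O(\tau)$. Lemma \ref{recoll} gives $\tilde\jmath\le CA+O(\tau)$, and $|\tilde Y'|\le C\sup\|\tilde G\|_\infty$. In these three bounds $C$ depends only on $\cY$. This fixes $C_0,C_1,C_2$, in that order. As in Lemma \ref{grow}, $\|\tilde G-\mu\|_1\lesssim L_*+\tau L_0$, which fixes $L_0$. The remaining bounds rest on two lemmas.

\begin{lemma}\label{TV}
$\TV(\tilde G(t))\lesssim L_*+L_1+\tau L_2$.
\end{lemma}

\begin{proof}
By approximation and lower semicontinuity we may assume that $j$ is smooth. Let $h\in\R^3$ with $r=|h|$ small, and put $d=\tilde G(t,y+h,v)-\tilde G(t,y,v)$. It suffices to bound $\iint_{|y|>\e+r}z^2|d|$ by $r$ times the right side. Consider the characteristics $y(s)=x_0+sv-X(s)$ and the shell $\Sigma=\{||y|-\e|\le r\}$. Call $(x_0,v)$ \textit{bad} if $y(0)\in\Sigma$, or if $q(s)=|y(s)|^2$ has a critical point $s\in[0,\tau]$ with $y(s)\in\Sigma$.

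\textit{Bad lines.} We claim that
\begin{equation}\label{bad}
\iint z^2w^{-1}\1_{\rm bad}\ud x_0\ud v\lesssim r .
\end{equation}
This is clear for the lines with $y(0)\in\Sigma$, and for $|v|>r^{-1/8}$. Near the ball, $|q''|=|2|v-V|^2-2y\cdot V'|\lesssim\vv^2$. Hence at all times $s'$ within $\sqrt r$ of a critical point in $\Sigma$,
\[
|q-\e^2|\lesssim\vv^2r,\qquad|y\cdot(v-V(s'))|\lesssim\vv^2\sqrt r .
\]
For given $(s',v)$, the set of such $y$ has volume $O(\vv^4r^{3/2}/|v-V(s')|)$. Integrating in $(s',v)$ and dividing by $\sqrt r$ proves (\ref{bad}). Since $w|d|\lesssim1$, the bad lines contribute $O(r)$.

\textit{Good lines.} Follow such a line backward from time $t$, until time $0$ or until it enters $\Sigma$ at a time $s$. On this stretch both $y$ and $y+h$ are in $D$. Subtract the two equations (\ref{it}) and use $\nu[G]\ge0$ and Lemma \ref{coll}(iii). The data and the collision terms contribute $O(r\,\TV(F_0)+r\tau L_2)$.

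It remains to estimate $d$ at the time $s$. The line crosses the whole shell monotonically during an interval $[s',s]$. Let $s_1,s_2\in[s',s]$ be the last times at which $y$ and $y+h$, respectively, lie on the sphere. Extend the emitted data by $\hat g(t,y,v)=(M_Yj)(t,y/|y|,v)$. Then
\[
|d(s)|\le\int_{s'}^s\Big(\big|(\p_t+(v-V)\cdot\nabla_y)\hat g\big|+C\vv w^{-1}\Big)+\big|\hat g(s_2,y(s_2)+h,v)-\hat g(s_2,y(s_2),v)\big| ,
\]
where the integral controls $\hat g(s_1,y(s_1),v)-\hat g(s_2,y(s_2),v)$ and the collision terms. Multiply by $z^2$ and integrate over lines. The first term becomes an integral over $[0,\tau]\times\Sigma\times\R^3$, which is $O(r(1+L_1))$. The second becomes an integral against $\e^2\ud\gamma\ud t$ of an increment of $M_Yj$ under a displacement $O(r)$ of $n$. It is also $O(r(1+L_1))$.
\end{proof}

\begin{lemma}\label{trace}
Suppose that $d$ has bounded variation along almost every characteristic of $V$, and that $(\p_t+(v-V)\cdot\nabla_y+\nu[G])d=\varpi$ along them. Let $\|\varpi\|$ be the total mass of $z|\varpi|$ up to time $t\le\tau$. Then
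\begin{align*}
|d(t)|_z&\le|d(0)|_z+\|\varpi\|+\e^2\int_0^t\!\int_{\gamma_-}z|d|\ud\gamma\ud s,\\
\e^2\int_0^t\!\int_{\gamma_+}z|d|\ud\gamma\ud s&\le|d(0)|_z+\|\varpi\|+\e^2\int_0^t\!\int_{\gamma_-}z|d|\,\1_{|n\cdot(v-V)|\le C\tau}\ud\gamma\ud s .
\end{align*}
\end{lemma}

\begin{proof}
On each maximal segment of a line in the gas, the final value of $|d|$ is at most its starting value plus the mass of $|\varpi|$ on the segment. The segments are disjoint, and each starts at time $0$ or on $\gamma_-$. A segment from $\gamma_-$ to $\gamma_+$ starts in the indicated slab, by Lemma \ref{recoll}. Now integrate over lines.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{P1}}]
The lines which touch the ball during a time interval of length $h$ have volume $O(h\vv)$. Along the others, $\tilde G$ changes by a translation of size $O(h\vv)$ and by the collision terms. These are $O(L_0)$ in $|\cdot|_z$, because they vanish when $G=\tilde G=\mu$. Therefore
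\begin{equation}\label{Lip}
|\tilde G(t+h)-\tilde G(t)|_z\lesssim h\big(L_*+\TV(\tilde G(t))\big).
\end{equation}
In particular $\tilde G(\cdot,\cdot,v)$ is BV in $(t,y)$ up to the wall, for almost every $v$.

We apply Lemma \ref{trace} to $d=\tilde G-G^\sharp$, where $G^\sharp$ is BV in $(t,y)$ and solves $(\p_t+\mathbf b\cdot\nabla_y+\nu^\sharp)G^\sharp=Q^\sharp$. After straightening the characteristics of $V$, the slicing theorem \cite[Section 3.11]{AFP} shows that $G^\sharp$ is BV along almost every one of them, and that its limits at the wall are its BV trace. Thus
\begin{equation}\label{src}
\varpi=\Qg(G,G)-Q^\sharp-(\nu[G]-\nu^\sharp)G^\sharp+\big(\mathbf b-(v-V)\big)\cdot\nabla_yG^\sharp .
\end{equation}

\textit{The BV bound for $\tilde\jmath$.} Let $\Psi$ be the rotation about a coordinate axis through the angle $h_2\zeta(|y|)$, where $\zeta\in C_c^\infty$ equals $1$ near $\e$. Take $G^\sharp=\tilde G(t+h_1,\Psi y,v)$, and let $h=h_1+|h_2|$ with $h_1\ge0$. Then $|\mathbf b-(v-V)|\lesssim h\vv$. By (\ref{Lip}) at $t=0$, and by Lemmas \ref{coll}(iii) and \ref{TV},
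\[
|d(0)|_z\lesssim hL_*,\qquad\|\varpi\|\lesssim h\tau(L_*+L_1+L_2+L_3).
\]
On $\gamma_-$, $d$ is the corresponding increment of $M_Yj$, except on a set where $|n\cdot(v-V)|\lesssim h\vv$. On that set we use $w|d|\lesssim1$. So the last term in the second inequality of Lemma \ref{trace} is $O(h+h\tau L_1)$. The factor $(n\cdot(V-v))_+$ in the definition of $\tilde\jmath$ changes by $O(h\vv)$. Hence
\[
\|\tilde\jmath\|_{BV}\lesssim L_*+\tau(L_1+L_2+L_3).
\]
Together with Lemma \ref{TV} and (\ref{Lip}), this allows us to fix $L_1,L_2,L_3$, in that order, as multiples of $L_*$. Then we take $\tau$ small, independently of $L_*$.

\textit{Two triples.} Take $\tilde G=\tilde G_1$ and $G^\sharp=\tilde G_2$. By (\ref{src}), $\|\varpi\|\lesssim L_*\int_0^t\Delta$. Where the two sets $\gamma_-$ overlap, $w|d|\lesssim|j_1-j_2|+|Y_1-Y_2|$. Where they differ, $|n\cdot(v-V_1)|\le|V_1-V_2|$. Lemma \ref{trace} now gives
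\[
|d(t)|_z\le CJ(t)+C_{L_*}\int_0^t\Delta,\qquad\int_0^t\!\int_{\gamma_+}z|d|\ud\gamma\ud s\le C\tau J(t)+C_{L_*}\int_0^t\Delta .
\]
The second integral controls the differences of $\tilde\jmath$ and of $\tilde Y$, up to $C\int_0^t|Y_1-Y_2|$. This proves (\ref{contr}).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
Let $C$ be the constant in (\ref{contr}), and reduce $\tau$ so that $C\tau\le\frac14$. The admissible triples form a complete space for the distance $\sup_te^{-\Gamma t}(\Delta+4CJ)$. By (\ref{contr}), our map is a contraction when $\Gamma$ is large. Its fixed point is the required solution.

Any other solution has $\|f\|_1$ bounded, by Lemma \ref{grow}. The proof of (\ref{contr}) used BV bounds only for the second solution. So (\ref{contr}) applies on successive short intervals, and gives uniqueness.
\end{proof}

\section{A Liouville Theorem for Outgoing Solutions}

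Linearize (\ref{B})--(\ref{N}) about a ball at rest at the origin. With $Z=(U,\Theta,\vartheta)$ in place of $Y$, the result is
\begin{gather}
(\p_t+v\cdot\nabla_x+\cL)d=0\qquad\text{for }|x|>\e,\label{L1}\\
d=\mu\Big(\rho+(U+\Theta\times n)\cdot v+\vartheta\frac{|v|^2}2\Big)\ \text{ on }\gamma_-,\qquad\int(n\cdot v)\,d\ud v=n\cdot U,\label{L2}\\
(m_1U',m_2\Theta',m_3\vartheta')=-\int_{\Sp}\!\int\Big(v,\ n\times v,\ \frac{|v|^2}2\Big)(n\cdot v)\,d\ud v\ud n .\label{L3}
\end{gather}
The flux condition determines $\rho=\rho(t,n)$. As in (\ref{wall}), the emitted values are $O(|Z|+I)/w$ and $Z'=\mathcal AZ+O(I)$, where $I$ is now formed from $d$. We extend $d$ by zero into the ball.

If $(d,Z)$ is a bounded solution for $t\le0$, then
\[
\varphi[d](t)=d(t)-\int_0^\infty S(r)Kd(t-r)\ud r
\]
is a beam. We call the solution \textit{outgoing} if
\begin{equation}\label{out}
d(t)=\varphi[d](t)+\int_0^\infty e^{r\cB}K\varphi[d](t-r)\ud r .
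\end{equation}
The integral converges by (\ref{beam}) and Lemma \ref{whole}. The condition says that the ball is the only source of the disturbance. It is needed, because the constant pair
\begin{equation}\label{const}
\bar\ell=\mu\Big(\bar u\cdot v+\bar\vartheta\frac{|v|^2-5}2\Big),\qquad\bar Z=(\bar u,0,\bar\vartheta)
\end{equation}
solves (\ref{L1})--(\ref{L3}) for all $\bar u$ and $\bar\vartheta$.

\begin{proposition}\label{Liou}
Let $\e>0$. Every outgoing solution with $\sup_{t\le0}(\|d\|_\infty+|Z|)<\infty$ vanishes.
\end{proposition}

We need a compactness lemma, which we state also for slowly moving balls.

\begin{lemma}\label{comp}
Let balls of radii $\e_k\to\e\ge0$ have centres $X_k(t)$, where $X_k(0)=0$ and $X_k'\to0$ locally uniformly. Let $(d_k,Z_k)$ be defined on intervals exhausting $(-\infty,0]$. Assume that, for every $L$:
\begin{enumerate}
\item[(a)] $\limsup_k\sup_{[-L,0]}(\|d_k\|_\infty+|Z_k|)\le C$, with $C$ independent of $L$;
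\item[(b)] on $[-L,0]$ the pair solves (\ref{L1})--(\ref{L3}) outside the moving ball, up to uniform errors $o(1)\vv/w$ in (\ref{L1}), $o(1)/w$ in the emitted values, and $o(1)$ in the other equations.
\end{enumerate}
Then every weak-$*$ limit point solves (\ref{L1}), and also (\ref{L2})--(\ref{L3}) if $\e>0$. If $d_k\rightharpoonup0$, then $\sup_vw|d_k|\to0$ and $Z_k\to0$, locally uniformly in $t\le0$ and $x$.
\end{lemma}

\begin{proof}
The boundary values are bounded and $Z_k$ is uniformly Lipschitz. We can therefore pass to the limit in Green's formula, written in the frame of the ball, and in the linear conditions (\ref{L2})--(\ref{L3}). This proves the first claim.

Suppose that $d_k\rightharpoonup0$. By the averaging lemma \cite{GLPS}, applied away from the wall, $\int d_k\psi\ud v\to0$ in $L^1_{\rm loc}(\mathrm dt\ud x)$ for each $\psi\in C_c^\infty$. By Lemma \ref{coll}(iv), the bounded functions $h_k=\sup_vw|Kd_k|$ tend to zero in $L^1_{\rm loc}$.

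Integrate (\ref{L1}) backward to the wall or to time $-L$. This gives
\begin{equation}\label{dk}
w|d_k|\le w|b_k|+\int_0^{t+L}e^{-c\vv s}h_k(t-s,x-sv)\ud s+Ce^{-c(t+L)}+o(1),
\end{equation}
where $b_k$ is the term carrying the emitted values. Multiply the integral by $\vv^3/w$ and integrate in $v$. The result tends to zero locally uniformly in $(t,x)$: use boundedness for $s\le s_0$, and the change of variables $v\mapsto x-sv$ for $s>s_0$. On $\gamma_+$, Lemma \ref{recoll} confines the support of $b_k$ to a slab of width $o(1)$. Letting $k$ and then $L$ tend to infinity, we find that $I_k\to0$ locally uniformly.

Hence $Z_k'=\mathcal AZ_k+o(1)$. By Lemma \ref{fm} and (a), $Z_k\to0$ locally uniformly, and so do the emitted values. Now (\ref{dk}) gives $\int|d_k|\ud v\to0$ locally uniformly. By Lemma \ref{coll}(ii), $h_k\to0$ locally uniformly. A last use of (\ref{dk}) completes the proof.
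\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{Liou}}]
Let $\mathcal X$ be the Banach space of complex-valued bounded outgoing solutions, with norm $\sup_{t\le0}(\|d\|_\infty+|Z|)$. Suppose that $\mathcal X\ne\{0\}$.

\textit{Step 1: reduction to a Floquet solution.} The shift $(d,Z)\mapsto(d,Z)(\cdot-1)$ has norm at most $1$ on $\mathcal X$. A boundary point $\lambda$ of its spectrum satisfies $|\lambda|\le1$ and is an approximate eigenvalue. Let $(d_k,Z_k)$ be approximate eigenvectors of norm $1$. By (\ref{out}), (\ref{beam}) and Lemma \ref{whole}, the norm of $\mathcal X$ is bounded by $C\sup_t(a[\varphi[d]]+|Z|)$. After a time shift we may therefore assume that
\[
a[\varphi[d_k]](0)+|Z_k(0)|\ge c>0 .
\]
Take a weak-$*$ limit $(d,Z)$. It solves (\ref{L1})--(\ref{L3}) by Lemma \ref{comp}. It is outgoing, because the part $r>L$ of (\ref{out}) is $O(L^{-1/2})$ uniformly in $k$. By the second claim of Lemma \ref{comp}, $d\not\equiv0$. Finally,
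\begin{equation}\label{Floq}
(d,Z)(t-1)=\lambda\,(d,Z)(t).
\end{equation}

\textit{Step 2: a stronger weight.} Let $w_1$ be the weight with exponent $\theta_1\in(\max\{\theta,\frac14\},\frac12)$. Write (\ref{L1}) as
\[
(\p_t+v\cdot\nabla_x+\nu)d=K_1d+K_0d,
\]
with $R$ so large that $K_1$ is small for both weights. The emitted values and $K_0d$ are $O(1/w_1)$. Integrating along characteristics and summing the Neumann series in $K_1$ gives $|d|\lesssim1/w_1$. In the rest of this proof the norms use $w_1$, so that $\|\cdot\|_2$ controls the norm of $L^2_xH$.

\textit{Step 3: the wall does not create energy.} Let $e=\frac12(m_1|U|^2+m_2|\Theta|^2+m_3|\vartheta|^2)$. We claim that
\begin{equation}\label{DG}
e'+\frac12\int_{\Sp}\!\int(n\cdot v)\frac{|d|^2}\mu\ud v\ud n\le0 .
\end{equation}
It suffices to consider real solutions. Write $d=\mu h$, and let $h_e$ be the polynomial in (\ref{L2}), extended to all $v$. By (\ref{L2}) and (\ref{L3}),
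\[
e'=-\iint(n\cdot v)h_eh\,\mu+\int\rho\,n\cdot U\ud n .
\]
A Gaussian integration gives $\frac12\int(n\cdot v)h_e^2\mu\ud v=(n\cdot U)(\rho+\frac52\vartheta)$, and $\int n\ud n=0$. So the left side of (\ref{DG}) equals $\frac12\iint(n\cdot v)(h-h_e)^2\mu$. This is nonpositive, since $h=h_e$ for $n\cdot v>0$.

\textit{Step 4: the dissipation vanishes.} For an integer $N\ge2$ let $\Phi(t)=e^{(t+N)\cB}d(-N)$, $-N\le t\le0$. By (\ref{out}), (\ref{Floq}) and Lemma \ref{whole},
\[
\|\Phi(t)\|_\infty\lesssim|\lambda|^N(1+t+N)^{-1/2}.
\]
The function $u=d-\Phi$ vanishes at time $-N$, and solves $\p_tu=\cB u$ on both sides of the sphere. Its outer and inner traces are $d-\Phi$ and $-\Phi$. Moreover $u-\int_{-N}^tS(t-s)Ku\ud s$ is a beam, so $\|u(t)\|_2$ is finite. Green's formula gives
\[
\frac12\frac{\mathrm d}{\mathrm dt}\|u\|^2_{L^2_xH}+\langle\cL u,u\rangle=\frac{\e^2}2\int_{\Sp}\!\int(n\cdot v)\frac{|d|^2-2\,\mathrm{Re}(d\bar\Phi)}\mu\ud v\ud n .
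\]
By (\ref{DG}),
\[
\int_{-N}^0\langle\cL u,u\rangle\ud t\le\e^2e(-N)+C\int_{-N}^0\|\Phi\|_\infty\ud t\lesssim|\lambda|^N\sqrt N .
\]
Put $\mathcal D_R=\int_{-1}^0\int_{|x|<R}\|(1-\Pi)d\|_H^2\ud x\ud t$. The coercivity of $\cL$ and (\ref{Floq}) give
\[
\mathcal D_R\sum_{k=0}^{N-1}|\lambda|^{2k}\lesssim_R|\lambda|^N\sqrt N .
\]
Letting $N\to\infty$ we obtain $\mathcal D_R=0$, both when $|\lambda|=1$ and when $|\lambda|<1$.

\textit{Step 5: conclusion.} We now have $d=\Pi d$, so $d$ is constant along lines in the gas. By (\ref{out}) and Lemma \ref{whole} with $p=4$, the norm $\|d(t)\|_4$ is bounded. Hence the vector $\alpha(t,x)$ of the five coefficients of $d$ is bounded in $L^4_x$. Let $|x|>\e$ and $\mathcal V=\{|v|<1,\ x\cdot v<0\}$. Backward rays with $v\in\mathcal V$ miss the ball. Therefore
\[
\int_{\mathcal V}|d(t,x,v)|\ud v\lesssim\int_{\mathcal V}|\alpha(t-s,x-sv)|\ud v\lesssim s^{-3/4}\to0\qquad(s\to\infty).
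\]
The polynomial $d/\mu$ vanishes on the open set $\mathcal V$. So $d\equiv0$, which contradicts Step 1.
\end{proof}

\section{Linear and Nonlinear Estimates}

For a solution on $[0,t_*]$, put $\delta=\nn{f_0}+|Y_0|$ and
\[
\cN=\sup_{t\le t_*}\Big\{(1+t)^{3/2}\big(\|f\|_\infty+|Y|\big)+(1+t)^{3/4}\|f\|_2\Big\}.
\]

\begin{proposition}\label{P3}
Given $\bar\e$, there are $\delta_1,C_*>0$ such that, for all $\e\le\bar\e$ and all $t_*$, the bound $\cN\le\delta_1$ implies $\cN\le C_*\delta$.
\end{proposition}

\begin{proof}
Define $\varphi=f-\int_0^tS(t-s)Kf(s)\ud s$ on the whole space. Then
\begin{equation}\label{rep}
f(t)=\varphi(t)+\int_0^te^{(t-s)\cB}K\varphi(s)\ud s .
\end{equation}
We split $\varphi=\varphi_1+\sigma$, where
\[
\varphi_1=S(t)f_0+\int_0^tS(t-s)Q(f,f)\ud s .
\]
In the gas, $(\p_t+v\cdot\nabla_x+\nu)f=Kf+Q(f,f)$. So $\sigma$ is a beam. By Lemma \ref{coll}(i), and since $\nu\simeq\vv$,
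\begin{equation}\label{phi1}
\nn{\varphi_1(t)}\lesssim(\delta+\cN^2)(1+t)^{-3/2},\qquad\|\varphi_1(t)\|_\infty\lesssim\delta e^{-ct}+\cN^2(1+t)^{-3}.
\end{equation}
Combining (\ref{rep}), (\ref{beam}) and Lemma \ref{whole}, we get
\begin{equation}\label{loc}
\cN\lesssim\delta+\cN^2+\sup_{t\le t_*}(1+t)^{3/2}\big(a[\sigma]+|Y|\big).
\end{equation}

Suppose the proposition is false. Then there are solutions with $\cN_k\to0$, $\delta_k/\cN_k\to0$ and $\e_k\to\e\in[0,\bar\e]$, where $\delta_k$ is the size of the data. By (\ref{loc}) there are times $t_k$ with
\begin{equation}\label{nontriv}
(1+t_k)^{3/2}\big(a[\sigma_k]+|Y_k|\big)(t_k)\ge c\,\cN_k .
\end{equation}
Lemma \ref{grow} and (\ref{phi1}) show that $(\nn{\varphi_k}+a[\sigma_k]+|Y_k|)/\cN_k\to0$ uniformly on bounded time intervals. Hence $t_k\to\infty$. Since also $\nn{\varphi_k(s)}\lesssim\cN_k(1+s)^{-3/2}$, dominated convergence gives
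\begin{equation}\label{early}
\cN_k^{-1}\int_0^{t_k}\nn{\varphi_k(s)}\ud s\to0 .
\end{equation}

For $-t_k\le t\le0$ define
\[
d_k(t,x,v)=\frac{t_k^{3/2}}{\cN_k}f_k(t_k+t,X_k(t_k)+x,v),\qquad Z_k(t)=\frac{t_k^{3/2}}{\cN_k}Y_k(t_k+t).
\]
These are $O((1+|t|)^{3/2})$. The errors made in linearizing (\ref{B})--(\ref{N}) are quadratic in $(f,Y)$, so the hypotheses of Lemma \ref{comp} hold. Let $(d,Z)$ be a weak-$*$ limit.

Rescale (\ref{rep}) in the same way, and let $r$ be the time spent under the semigroup. The rescaled $\varphi_k$ converge weakly-$*$ to $\varphi[d]$, so the part $r\le L$ of the integral converges to the corresponding part of (\ref{out}). The part $L<r\le t_k/2$ is $O(L^{-1/2})$, by Lemma \ref{whole}. The part $r>t_k/2$ tends to zero, by (\ref{early}). So $d$ satisfies (\ref{out}).

If $\e>0$, then $d=0$ by Proposition \ref{Liou}. If $\e=0$, then $\varphi[d]$ is carried by the lines through the origin. It vanishes almost everywhere, and again $d=0$. By Lemma \ref{comp}, $d_k$ and $Z_k$ tend to zero locally uniformly. In view of the definition of $\sigma$ and (\ref{phi1}), this contradicts (\ref{nontriv}).
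\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T2}}]
Suppose $\cN\le C_*\delta$ on $[0,t_*]$; we may take $C_*$ large enough that this holds for $t_*=0$. Theorem \ref{T1} extends the solution by a time $\tau$ which does not depend on $t_*$. By Lemma \ref{grow}, $\cN\le CC_*\delta$ on the longer interval. If $\delta_0$ is small this is at most $\delta_1$, and Proposition \ref{P3} restores the bound $\cN\le C_*\delta$. This proves global existence and (\ref{decay}). In particular $X(t)$ converges as $t\to\infty$.

To prove (\ref{tail}), define $(\bar\ell,\bar Z)$ by (\ref{const}), with
\[
\bar u=\tfrac23(4\pi\kappa_1)^{-3/2}\mathbf p,\qquad\bar\vartheta=\tfrac25(4\pi\kappa_2)^{-3/2}\mathbf q .
\]
Let $\chi(t)=(1+t)^{-3/2}$. We fill the ball with the expected profile:
\[
\tilde f=f+\chi\bar\ell\,\1_{|x-X(t)|<\e},\qquad\tilde\varphi=\tilde f-\int_0^tS(t-s)K\tilde f\ud s .
\]
Then (\ref{rep}) holds for $(\tilde f,\tilde\varphi)$. Moreover $\tilde\varphi-\varphi_1$ is a beam, so $\nn{\tilde\varphi}\lesssim\chi$.

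Take the five moments of (\ref{rep}) and let $t\to\infty$. Since $Y\to0$ and (\ref{pq}) is conserved, the moments of $\int_0^\infty K\tilde\varphi\ud s$ against $v$ and $\frac12(|v|^2-5)$ are $\mathbf p$ and $\mathbf q$. By Lemma \ref{whole} and dominated convergence,
\begin{equation}\label{far}
t^{3/2}\int_0^{t/2}e^{(t-s)\cB}K\tilde\varphi(s)\ud s\rightharpoonup\bar\ell .
\end{equation}

Let $t_k\to\infty$ be arbitrary, and put
\[
d_k=t_k^{3/2}(\tilde f-\chi\bar\ell)(t_k+t,X(t_k)+x,v),\qquad Z_k=t_k^{3/2}(Y-\chi\bar Z)(t_k+t).
\]
The function $d_k$ vanishes in the ball. The pair $(\bar\ell,\bar Z)$ solves (\ref{L1})--(\ref{L3}), and $\chi'=o(\chi)$. So Lemma \ref{comp} applies. Let $(d,Z)$ be a weak-$*$ limit. We pass to the limit in (\ref{rep}) as before, using (\ref{far}) in place of (\ref{early}), and obtain
\[
d+\bar\ell=\varphi[d+\bar\ell]+\int_0^\infty e^{r\cB}K\varphi[d+\bar\ell](t-r)\ud r+\bar\ell .
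\]
Since $K\bar\ell=\nu\bar\ell$, we have $\varphi[\bar\ell]=0$. So $d$ is outgoing, and $d=0$ by Proposition \ref{Liou}. Lemma \ref{comp} gives $Z_k(0)\to0$, which is (\ref{tail}).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T3}}]
Let $\cY=\{\mathcal E\le\mathcal E(Y_0)+1\}$, and take $\theta<1/(2\max_{\cY}T)$. We show that after a fixed time the hypothesis of Theorem \ref{T2} holds, with $\bar\e=1$.

\textit{Step 1: bounds on a fixed interval.} Fix $t_1$, and a constant $A$ to be chosen below independently of $t_1$. Suppose that $\|F\|_\infty\le C_1A$ and $Y\in\cY'$ on a subinterval $[0,t']$ of $[0,t_1]$. We write $o(1)$ for quantities which tend to zero with $\e$, uniformly on this subinterval, for fixed $t_1$ and $A$.

Lemma \ref{grow} gives $\|f\|_1=o(1)$. In (\ref{Duh}), Lemma \ref{coll}(ii) and the change of variables $v\mapsto x-sv$ give
\[
\int\vv^3|g|\ud v\lesssim\e+\int_0^t\Big(\eta+C_\eta\min\big\{1,s^{-3}\|f(t-s)\|_1\big\}\Big)\mathrm ds .
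\]
Since $\eta$ is arbitrary, the left side is $o(1)$, up to and including the wall.

Next consider a returning particle with flight time $s$, and apply Lemma \ref{recoll}. If $s\le\sqrt\e$, its velocity lies in a slab of width $O(\sqrt\e)$. Otherwise it lies within $2\sqrt\e$ of the curve $s\mapsto\bar V$, which has length $O(t_1)$. Hence $I=o(1)$. By (\ref{wall}) and Lemma \ref{fm},
\begin{equation}\label{Yfm}
Y=Y^{\rm fm}+o(1),\qquad j[F]=j[\mu]+o(1).
\end{equation}
Thus $Y\in\cY$, and $j[F]$ lies between two positive constants which depend only on $\cY$.

By (\ref{Duh}), $F-g$ is at each point a convex combination of $\mu$ and of an emitted value $M_Yj[F]$. Therefore
\[
ce^{-C|v|^2}\le F-g\le A_1/w,
\]
with constants depending only on $\cY$. The lower bound gives $\nu[F]\ge\nu_*(\cY)>0$. The upper bound and Lemma \ref{coll}(ii) give
\[
w\,\Qg(F,F)\le CA_1^2+C_A\,w\cK g=CA_1^2+o(1).
\]
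Integrating (\ref{B}) along characteristics, we obtain
\[
\|F\|_\infty\le\max\{\|F_0\|_\infty,A_1\}+(CA_1^2+1)/\nu_* .
\]
We choose $A\ge1$ to be an upper bound for the right side. By Theorem \ref{T1} and induction in steps of length $\tau$, the solution exists on $[0,t_1]$ when $\e$ is small, and all these bounds hold there.

\textit{Step 2: smallness at time $t_1$.} The constants in this step do not depend on $t_1$. By (\ref{wall}), (\ref{Yfm}), Lemma \ref{fm} and the damping $\nu_*$, we have $w|b|\lesssim e^{-ct}+o(1)$. Hence $\int|f|\ud v\lesssim e^{-ct}+o(1)$, and
\[
w|\mathcal H|\le C\eta+C_\eta e^{-ct}+o(1).
\]
Inserting this in (\ref{Duh}) gives, with a smaller $c$,
\[
\nn{f(t_1)}+|Y(t_1)|\le C\eta+C_\eta e^{-ct_1}+o(1).
\]
Choose $\eta$ small, then $t_1$ large, then $\e$ small. The right side is then below any prescribed $\delta\le\delta_0$, and Theorem \ref{T2} applies from time $t_1$. It gives global existence, (\ref{tail}), and $|Y|\lesssim\delta$ for $t\ge t_1$. Since $\delta$ is arbitrary, (\ref{Yfm}) shows that $Y-Y^{\rm fm}\to0$ uniformly on $[0,\infty)$.
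\end{proof}

\section*{Appendix. The Free-Molecular Law is Dissipative}

We prove Lemma \ref{fm} by an entropy computation of Darroz\`es--Guiraud type. Smoothness of $\cG(\cdot,\mu)$ follows from the substitution $v\mapsto v+V$. At $Y=0$ the emitted distribution is $\mu$, so $\cG(0,\mu)=0$.

Let $\tilde M=M_Yj[\mu]$. Take $F=\mu$ on $\gamma_+$ and $F=\tilde M$ on $\gamma_-$. The mass flux vanishes for each $n$, so (\ref{N}) gives
\begin{align*}
\nabla\mathcal E\cdot\cG(Y,\mu)&=\iint\Big(\frac{|v|^2}2-\frac{|v-u_w|^2}{2T}\Big)n\cdot(V-v)F\ud v\ud n\\
&=\int_{\gamma_+}\mu\log\frac{\tilde M}\mu\ud\gamma-\int_{\gamma_-}\tilde M\log\frac{\tilde M}\mu\ud\gamma .
\end{align*}
We use the inequalities
\[
\mu\log\frac{\tilde M}\mu\le\tilde M-\mu-\big(\sqrt{\tilde M}-\sqrt\mu\big)^2,\qquad-\tilde M\log\frac{\tilde M}\mu\le\mu-\tilde M .
\]
The function $\tilde M$ has flux $j[\mu]$ through both half-spaces. Hence $\int_{\gamma_+}(\tilde M-\mu)\ud\gamma=0$, and $\int_{\gamma_-}(\mu-\tilde M)\ud\gamma=-\int n\cdot V\ud n=0$. Therefore
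\[
\nabla\mathcal E\cdot\cG(Y,\mu)\le-\int_{\gamma_+}\big(\sqrt{\tilde M}-\sqrt\mu\big)^2\ud\gamma .
\]
Restrict the velocity integral to the unit ball centred at $V-2n$. There, uniformly for $Y$ in a compact set, the integrand is comparable to $|\log(\tilde M/\mu)|^2$. The function $\log(\tilde M/\mu)$ is a polynomial in $v$, whose nonconstant part is $u_w\cdot v/T+(1-1/T)|v|^2/2$. By equivalence of norms on polynomials, the right side is at most
\[
-c\int_{\Sp}\big(|V+\Lambda\times n|^2+|T-1|^2\big)\ud n\le-c'|Y|^2 .
\]
Finally, $\mathcal E\simeq|Y|^2$ on compact subsets of $\{T>0\}$. This gives the exponential decay of $Y^{\rm fm}$ and, on taking the quadratic part at $Y=0$, that of $e^{t\mathcal A}$. \qed

\end{document}
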